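\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\def\bH{\mathbb{H}}
\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\dd{\mathrm{d}}
\def\eps{\varepsilon}
\def\br#1{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\begin{document}

\title[A Bragg glass with a random field at the boundary]{A Bragg Glass in the XY Model with a Random Field at the Boundary}
\author{Claude}
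\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the XY model in a lattice half-space, with a Gaussian random field that lives on the boundary or decays away from it. Feldman and Vinokur predicted that in dimension three such a field destroys long range order but preserves topological order. We prove that the magnetisation of every layer carrying the field vanishes, at every temperature. For the Villain ground state in a weak field we prove that the size and the depth of vortex lines have tails lighter than any power, and that the variance of the phase grows at most logarithmically. This gives a three-dimensional Bragg glass in a model in which vortices are allowed. In dimensions four and higher the same ground state is shown to have long range order.
\end{abstract}
\maketitle

\medskip

{\bf MSC Classification 2020:} 82B44; 60K35; 82B20; 60G15.

\section{Introduction}
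Our purpose is to show that a random field can destroy the long range order of a three-dimensional XY magnet without making its vortices proliferate. A phase with these two properties, in which the angle of the spins fluctuates at most logarithmically, is called a Bragg glass. We obtain it from disorder concentrated at the boundary of the sample.

Let $d\ge 3$, $s=d-1$ and $\bH=\bZ^s\times\{1,2,\ldots\}$. We write $x=(x',z_x)$ and call $z_x$ the depth of $x$. For spins $\sigma_x$ on the unit circle of $\mathbb{C}=\bR^2$ define $\eta_a(x)\in(-\pi,\pi]$ by $\sigma_{x+e_a}=\e^{\ii\eta_a(x)}\sigma_x$, $a=1,\ldots,d$. We are concerned with the minimisers of the Villain energy
\begin{equation}\label{1E1}
H(\sigma;h)=\frac12\sum_{x\in\bH}\sum_{a=1}^d\eta_a(x)^2-\sum_{x\in\bH}\eps_x\,h_x\cdot\sigma_x .
\end{equation}
Here $h_x$ are independent standard Gaussian vectors in $\bR^2$. The deterministic intensities $\eps_x$ vanish outside a finite set and satisfy
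\begin{equation}\label{1E2}
0\le \eps_x\le \eps/z_x .
\end{equation}
All estimates will be uniform in this finite set.

For a field of constant intensity in the whole of $\bZ^d$, Imry and Ma \cite{IM} predicted, and Aizenman and Wehr \cite{AW} proved, that there is no magnetisation if $d\le4$. Rates were found by Dario, Harel and Peled \cite{DHP}; in the marginal dimension their rate is a negative power of $\log\log$ of the size of the box. Giamarchi and Le Doussal \cite{GL}, Gingras and Huse \cite{GH} and Fisher \cite{F} argued that for $d=3$ a weak field nevertheless creates no large vortex loops. Rigorous results on the fluctuations of the angle, such as those of Dembin, Elboim, Hadas and Peled \cite{DEHP}, concern elastic models, from which vortices are excluded by definition. In the presence of vortices, order is known for the pure model, see Fr\"ohlich and Spencer \cite{FS}, and for certain kinds of disorder that respect the rotation symmetry, see Garban and Spencer \cite{GS}. We know of no earlier proof of topological order in a model whose magnetisation is destroyed by a random field.

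The boundary problem was posed by Feldman and Vinokur \cite{FV}. A region of size $\ell$ gains an energy of order $\ell^{(d-1)/2}$ from the boundary and pays an elastic energy of order $\ell^{d-2}$. From this comparison and a renormalisation group calculation they concluded that long range order survives if $d>3$, whereas for $d=3$ it is lost and topological order remains.

We prove these statements for the ground state of \eqref{1E1} when $\eps$ is small. The main estimate is
\begin{equation}\label{1E3}
\P\left(y\text{ belongs to a cluster of at least }m\text{ vortex sites}\right)\le C\exp\left(-c\,\eps^{-2}\log^2(m+z_y)\right).
\end{equation}
Moreover, if $M_Q$ is the average of the spins over a horizontal cube $Q$ of side $\ell$, then
$$
\E|M_Q|^2\ge1-C\eps^2\quad\text{if }d\ge4,\qquad \E|M_Q|=O\big((\log\ell)^{-1/4}\big)\quad\text{if }d=3.
$$
The last bound requires $\eps_x$ to be bounded below on $Q$. It holds also for the $O(N)$ models, at every temperature and for every $\eps$.

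Some parts of the picture in \cite{FV} are not proved here. We show that a layer has no magnetisation only if it carries some field, however weak, so the conclusion for all layers needs a profile such as $\eps_x=\eps\e^{1-z_x}$. Our bound on the variance of the phase is $\log\ell$, while the predicted order is $\log\log\ell$. We do not treat topological order for strong fields, for the cosine interaction or at positive temperature. The problem with a field of constant intensity in the whole space is also not addressed.

To prove \eqref{1E3} we remove a group of vortices by rotating the spins and the field together, and compare the change of the ground energy with a Gaussian process. This scheme is due to Ding and Zhuang \cite{DZ}, who used it for discrete spins, building on \cite{FFS}. Two difficulties are absent there: vortices interact at long range, and $d=3$ is marginal. We extend the noise into $\bH$ as a vector field whose size at depth $z$ is of order $1/z$. Such a field is then controlled by inequalities of the type
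$$
\sum_{x\in\bH}\frac{|j(x)|}{z_x}\le C\sum_{x\in\bH}|j(x)|^2,
$$
which hold for the current $j$ of a system of vortices because its circulations are multiples of $2\pi$.

Section \ref{S2} contains the Gaussian inequalities that we need. Ground states and vortices are defined in Section \ref{S3}, and the currents of vortices are estimated in Section \ref{S4}. In Section \ref{S5} we choose the vortices to be removed. Estimate \eqref{1E3} is Theorem \ref{6T2} of Section \ref{S6}. Finally, in Section \ref{S7} we study the phase (Theorem \ref{7T3}) and the magnetisation (Theorem \ref{7T4}).

\section{Gaussian processes and convex functions}\label{S2}
Throughout, $(\cdot,\cdot)$ and $\|\cdot\|$ are the $\ell^2$ scalar product and norm. Distances between lattice points are measured in the maximum norm $|\cdot|$, and $\br{x}=1+|x|$. The constants $C,c>0$ depend only on $d$, and in Section \ref{S72} on $N$.

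In this section $h$ is a standard Gaussian vector in $\bR^p$. We recall the following consequence of Talagrand's majorizing measure theorem \cite{T}; see \cite[Theorems 8.5.5 and 8.6.1]{V}.

\begin{theorem}\label{2T1}
Let $\mathcal T\subset\bR^p$ be a countable set containing $0$. Let $(Y_t)_{t\in\mathcal T}$ be a real process such that $Y_0=0$ and $\E\e^{\lambda(Y_t-Y_{t'})}\le\e^{\lambda^2\|t-t'\|^2/2}$ for all $t,t'\in\mathcal T$ and $\lambda\in\bR$. Then for any $u>0$, with probability at least $1-2\e^{-u^2}$,
$$
\sup_{t}|Y_t|\le C\Big(\E\sup_t\,(h,t)+u\sup_t\|t\|\Big),
$$
where $C$ is a universal constant.
\end{theorem}

The hypothesis will be checked by means of the next result. Its proof is a Gaussian change of variables of the kind studied by Ramer \cite{R}.

\begin{proposition}\label{2P1}
Let $\Phi\colon\bR^p\to\bR$ be convex and Lipschitz, and let $A$ be an antisymmetric matrix with $\|A\nabla\Phi\|\le L$ almost everywhere. Then both
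$$
Y=(Ah,\nabla\Phi(h))\qquad\text{and}\qquad Y=\Phi(\e^Ah)-\Phi(h)
$$
satisfy $\E\e^{\lambda Y}\le\e^{\lambda^2L^2/2}$ for all $\lambda\in\bR$. In particular $\E Y^2\le L^2$.
\end{proposition}
\begin{proof}
By mollification and Fatou's lemma we may assume that $\Phi$ is smooth. Put $S(h)=h+\lambda A\nabla\Phi(h)$. If $S(h)=S(\tilde h)$, then antisymmetry gives $(h-\tilde h,\nabla\Phi(h)-\nabla\Phi(\tilde h))=0$. The Hessian $\Phi''$ is non-negative, so it annihilates $h-\tilde h$ along the segment from $h$ to $\tilde h$. Hence $\nabla\Phi(h)=\nabla\Phi(\tilde h)$, and so $h=\tilde h$. Thus $S$ is injective. Moreover
$$
\det S'=\det\big(I+\lambda(\Phi'')^{1/2}A(\Phi'')^{1/2}\big)\ge1,
$$
because the matrix added to $I$ is antisymmetric. Therefore
$$
1\ge(2\pi)^{-p/2}\int\e^{-\|S(h)\|^2/2}\,\dd h=\E\exp\Big(\lambda(Ah,\nabla\Phi(h))-\frac{\lambda^2}{2}\|A\nabla\Phi(h)\|^2\Big),
$$
which proves the first claim. The second variable is the average over $t\in[0,1]$ of the first one evaluated at the standard Gaussian vector $\e^{tA}h$. It remains to apply Jensen's inequality.
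\end{proof}

\section{Ground states and vortices}\label{S3}
Let $\partial_af(x)=f(x+e_a)-f(x)$, let $\partial_a^*$ be its adjoint on $\bZ^d$, and let $\nabla f=(\partial_af)_a$. For a vector field $u$ put $(\curl u)_{ab}=\partial_au_b-\partial_bu_a$. The letters $\mu,\nu$ are reserved for horizontal indices, $\mu,\nu<d$.

Denote by $\cD$ the space of functions $f$ on $\bH$ which tend to $0$ at infinity and have $\|\nabla f\|<\infty$. We use three standard facts, valid since $d\ge3$. Finitely supported functions are dense in $\cD$. The Sobolev inequality $\|f\|_{\ell^{2d/(d-2)}}\le C\|\nabla f\|$ holds on $\cD$. Every square summable vector field on $\bH$ with zero curl is the gradient of an element of $\cD$.

\begin{definition}\label{3D1}
Let $\cX$ be the set of spin configurations such that $\|\eta\|<\infty$ and $\sigma_x\to1$ as $|x|\to\infty$. A \emph{ground state} is a minimiser of \eqref{1E1} in $\cX$. We write
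$$
\Phi(h)=-\inf_{\sigma\in\cX}H(\sigma;h).
$$
\end{definition}

Ground states exist. Indeed, a minimising sequence has a pointwise convergent subsequence, and by the Sobolev inequality for $\sigma-1$ and Fatou's lemma the limit is a minimiser in $\cX$. We fix any measurable choice of a ground state. The principal argument of any $\sigma\in\cX$ belongs to $\cD$, so by density the infimum may also be taken over configurations equal to $1$ outside a finite set.

The function $\Phi$ is convex, it depends on finitely many variables, and $(\eps_x\sigma_x)_x$ is a subgradient at $h$. Hence $\nabla_{h_x}\Phi=\eps_x\sigma_x$ almost surely. Define the \emph{torque} by $\tau_x=\eps_x\,h_x\cdot(\ii\sigma_x)$. Proposition \ref{2P1}, with $A$ the multiplication by $\pm\ii f$, gives the following.

\begin{corollary}\label{3C1}
For any deterministic $f\colon\bH\to\bR$, both $Y=(f,\tau)$ and $Y=\Phi(\e^{\ii f}h)-\Phi(h)$ satisfy
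$$
\E\e^{\lambda Y}\le\exp\Big(\frac{\lambda^2}{2}\sum_x\eps_x^2f(x)^2\Big),\qquad\lambda\in\bR.
$$
\end{corollary}

\begin{definition}\label{3D2}
A \emph{vortex configuration} is a finitely supported antisymmetric family of functions $r_{ab}\colon\bH\to\{0,\pm2\pi\}$ such that
\begin{equation}\label{3E1}
\partial_ar_{bl}+\partial_br_{la}+\partial_lr_{ab}=0\qquad\text{on }\bH .
\end{equation}
The \emph{vorticity} of the ground state is $q=\curl\eta$. The points of $\supp q$ are called \emph{vortex sites}. A \emph{cluster} is a connected component of $\supp q$, two sites being adjacent if $|x-y|=1$.
\end{definition}

Since $\|\eta\|<\infty$, the vorticity is a vortex configuration. So is its restriction to any union of clusters, because each equation \eqref{3E1} involves only mutually adjacent sites.

\begin{example}\label{3Ex1}
Let $\eps_x=\eps$ on a large cube of the layer $z=1$, and $\eps_x=0$ elsewhere. This is the setting of \cite{FV}. Vortices do occur: sufficiently large fields with directions $1,\ii,-1,-\ii$ at the corners of a plaquette force one.
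\end{example}

\begin{example}\label{3Ex2}
Let $\eps_x=\eps\e^{1-z_x}$ in a large box adjacent to the boundary. Then \eqref{1E2} holds and every layer of the box carries a field.
\end{example}

\section{Green kernels}\label{S4}
Let $G$ be the Green function of $-\Delta=\sum_a\partial_a^*\partial_a$ on $\bZ^d$. It is even in each coordinate, and its asymptotic expansion, see \cite{U}, gives
\begin{equation}\label{4E1}
G(x)\ge c\br{x}^{2-d},\qquad|\nabla^mG(x)|\le C\br{x}^{2-d-m},\quad m=0,1,2,3.
\end{equation}
Put $\bar y=(y',1-z_y)$. The Green kernel of the graph $\bH$ is $\cG(x,y)=G(x-y)+G(x-\bar y)$.

We extend a vortex configuration $r$ to $\bZ^d$ by
$$
r_{\mu\nu}(x',1-z)=r_{\mu\nu}(x',z),\qquad r_{\mu d}(x',-z)=-r_{\mu d}(x',z),\qquad r_{\mu d}(x',0)=0.
$$
Then \eqref{3E1} holds on $\bZ^d$. The \emph{current} of $r$ is the vector field
$$
(j_r)_b=\sum_a\partial_a^*\,G*r_{ab}.
$$
By \eqref{3E1}, $\curl j_r=r$. By antisymmetry $\sum_b\partial_b^*(j_r)_b=0$, and by reflection $(j_r)_d(x',0)=0$. From now on $j_r$ is restricted to $\bH$, where it is orthogonal to $\nabla\cD$. A plaquette with circulation $\pm2\pi$ contributes at least $\pi^2$ to $\|j_r\|^2$, so
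\begin{equation}\label{4E2}
\|j_r\|^2\ge\max\{\pi^2,\,c\,|\supp r|\},\qquad r\neq0.
\end{equation}

\begin{proposition}\label{4P2}
There is a matrix-valued kernel $K$ such that $j_r(x)=\sum_{y\in\bH}K(x,y)r(y)$ for every vortex configuration $r$, and
\begin{equation}\label{4E3}
|K(x,y)|\le C\min\big\{\br{x-y}^{1-d},\,z_y\br{x-y}^{-d}\big\},\qquad|\nabla_yK(x,y)|\le C\br{x-y}^{-d}.
\end{equation}
Moreover, for any two vortex configurations $r$ and $\rho$,
\begin{equation}\label{4E4}
|(j_r,j_\rho)|\le C\sum_{x\in\supp r}\ \sum_{y\in\supp\rho}\min\big\{\br{x-y}^{2-d},\,z_xz_y\br{x-y}^{-d}\big\}.
\end{equation}
\end{proposition}
\begin{proof}
For $\kappa=0,1$ let $D_\kappa(x,y)=G(x-y)-G(x-(y',\kappa-z_y))$. With sums over $y\in\bH$,
\begin{equation}\label{4E5}
G*r_{\mu d}(x)=\sum_yD_0(x,y)r_{\mu d}(y),\quad G*r_{\mu\nu}(x)=\sum_y\big[D_1(x,y)+2G(x-\bar y)\big]r_{\mu\nu}(y).
\end{equation}
Summation by parts on $\bZ^d$ and the reflection symmetry give
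\begin{equation}\label{4E6}
(j_r,j_\rho)=\sum_{a<b}\sum_{x\in\bH}r_{ab}(x)\,G*\rho_{ab}(x).
\end{equation}

The $x$-differences of $D_\kappa$ satisfy \eqref{4E3}. This is immediate from \eqref{4E1}, except for the bound $Cz_y\br{x-y}^{-d}$ when $|x-y|\ge4z_y$. That bound follows on writing $D_\kappa$ as a sum of at most $2z_y$ vertical differences of $G$. Next, evenness and \eqref{4E1} imply $|\partial_dG(x',u)|\le C(1+|u|)\br{(x',u)}^{-d}$. Summing over $|z_x-z_y|\le u<z_x+z_y-\kappa$ we obtain $|D_\kappa(x,y)|\le Cz_xz_y\br{x-y}^{-d}$. Thus $D_\kappa$ is bounded by the kernel in \eqref{4E4}.

It remains to treat the term $G(x-\bar y)$. For any function $g$ we have $\sum_yg\,r_{\mu\nu}=-\sum_yz_y\,\partial_d(g\,r_{\mu\nu})$. Using \eqref{3E1} and summing by parts horizontally, we get
\begin{multline}\label{4E7}
\sum_yg(y)r_{\mu\nu}(y)\\
=-\sum_yz_y\big[\partial_dg(y)\,r_{\mu\nu}(y)-\partial_\mu^*g(y+e_d)\,r_{\nu d}(y)-\partial_\nu^*g(y+e_d)\,r_{d\mu}(y)\big].
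\end{multline}
Note that $\br{x-\bar y}\ge c(\br{x-y}+z_x+z_y)$. One application of \eqref{4E7} shows that the contribution of $G(x-\bar y)$ to $j_r$ is given by a kernel of the form $z_y\nabla^2G(x-\bar y)$, up to bounded shifts of the argument. This kernel satisfies \eqref{4E3}. In \eqref{4E6} we apply \eqref{4E7} in both variables. The resulting kernel has the form $z_xz_y\nabla^2G(x-\bar y)$, and it is bounded as in \eqref{4E4}.
\end{proof}

The circulations of $j_r$ are multiples of $2\pi$, and $|j_r(x)|=O(|x|^{-d})$ by \eqref{4E3}. Hence there is a unique $w_r\in\cX$ such that
$$
w_r(x+e_a)=\e^{\ii(j_r)_a(x)}w_r(x),\qquad x\in\bH,\ a=1,\ldots,d.
$$
We can now state the usual decomposition into a spin wave and a vortex part, which goes back to Villain \cite{Vi}.

\begin{corollary}\label{4C2}
For the ground state, $\eta=\nabla\varphi+j_q$, where $\varphi(x)=\sum_y\cG(x,y)\tau_y$. If $r$ is the restriction of $q$ to a union of clusters, then
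\begin{equation}\label{4E8}
\Phi(\overline{w_r}\,h)-\Phi(h)\ge\frac12\|j_r\|^2+(j_r,j_{q-r}).
\end{equation}
\end{corollary}
\begin{proof}
The field $\eta-j_q$ has zero curl, so it equals $\nabla\varphi$ for some $\varphi\in\cD$. For real $f\in\cD$ the first term of the energy of $\e^{\ii tf}\sigma$ is at most $\frac12\|\eta+t\nabla f\|^2$, with equality at $t=0$. Minimality therefore gives $(\nabla\varphi,\nabla f)=(\eta,\nabla f)=(f,\tau)$, and we take $f=\cG(x,\cdot)$. Similarly,
$$
H(\sigma;h)-H(\overline{w_r}\,\sigma;\overline{w_r}\,h)\ge\frac12\|\eta\|^2-\frac12\|\eta-j_r\|^2=(j_q,j_r)-\frac12\|j_r\|^2,
$$
which yields \eqref{4E8}.
\end{proof}

In dimension three we also need the logarithm in the energy of a vortex line. It is supplied by the following lattice version of the Jacobian estimate of Jerrard and Soner \cite{JS}.

\begin{proposition}\label{4P3}
Let $g$ be a finitely supported function on $\bZ^2$, let $\rho\ge2$, and let $V$ be the set of sites within distance $\rho+3$ of $\supp g$. If $u$ is a vector field with $\curl u\in2\pi\bZ$ on $V$, then
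$$
\Big|\sum_yg(y)\curl u(y)\Big|\le C\Big(\frac{\|g\|_\infty}{\log\rho}+\rho\|\nabla g\|_\infty\Big)\sum_{y\in V}|u(y)|^2 .
$$
\end{proposition}
\begin{proof}
Set $u=0$ outside $V$ and write $\omega=\curl u$. Within distance $\rho+2$ of $\supp g$ we still have $\omega\in2\pi\bZ$, and so $|\omega|\le\omega^2$ there. Extend $g$ to $\bR^2$ by bilinear interpolation. For $\xi\in\bR^2$ let $\omega_\lambda(\xi)$ be the sum of $\omega$ over the Euclidean disc with centre $\xi$ and radius $\lambda$. If $\lambda\le\rho$ and $g(\xi)\ne0$, then $\omega_\lambda(\xi)\in2\pi\bZ$, and so $|\omega_\lambda(\xi)|\le\omega_\lambda(\xi)^2$. Comparing $g$ with its averages over discs we obtain
$$
\Big|\sum_yg\,\omega\Big|\le\|g\|_\infty I_\lambda+C\rho\|\nabla g\|_\infty\|u\|^2,\qquad I_\lambda=\lambda^{-2}\int_{\bR^2}\omega_\lambda(\xi)^2\,\dd\xi .
$$
The Fourier transform of the disc is bounded by $C\lambda^2(1+\lambda|k|)^{-3/2}$. Also $|\widehat\omega(k)|\le C\min\{1,|k|\}\,|\widehat u(k)|$, and $\widehat u$ is periodic. By Plancherel's theorem, with $\lambda$ running over $1,2,4,\ldots$,
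$$
\sum_\lambda I_\lambda\le C\int_{\bR^2}|\widehat\omega(k)|^2\min\{|k|^{-2},|k|^{-3}\}\,\dd k\le C\int_{\bR^2}\frac{|\widehat u(k)|^2}{(1+|k|)^3}\,\dd k\le C\|u\|^2.
$$
Hence $I_\lambda\le C\|u\|^2/\log\rho$ for some $\lambda\le\rho$.
\end{proof}

For $y\in\bH$ let $U_y=\{x\in\bH\colon|x-y|\le z_y/2\}$. For $f\colon\bH\to[0,\infty)$ put
$$
\cN f(y)=z_y\max_{U_y}f+z_y\sum_{x\in\bH}\frac{f(x)}{(z_y+|x-y|)^d}.
$$

\begin{proposition}\label{4P4}
For any vortex configuration $r$, any $f\ge0$ with $\cN f$ finite, and any $t>0$,
$$
\sum_xf(x)|j_r(x)|\le Ct\,\|j_r\|^2+C\sum_{y\in\supp r}\cN f(y)\,\mathbf 1\big\{\cN f(y)>t\log(1+z_y)\big\}.
$$
\end{proposition}
\begin{proof}
Write $|j_r(x)|=v(x)\cdot j_r(x)$ with unit vectors $v(x)$. The left hand side equals $\sum_yA(y)\cdot r(y)$, where $A(y)=\sum_xf(x)K(x,y)^*v(x)$. Treating $x\in U_y$ and $x\notin U_y$ separately, we deduce from \eqref{4E3} that
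\begin{equation}\label{4E9}
|A(\tilde y)|+z_y^{1/2}|\nabla A(\tilde y)|\le C\,\cN f(y)\qquad\text{if }|\tilde y-y|\le z_y/4 .
\end{equation}

Take a Whitney partition of unity $(\chi_\alpha)$ of the half-space. Thus $\chi_\alpha$ is supported in a cube of radius $z_\alpha/20$ centred at depth $z_\alpha$, its Lipschitz constant is at most $C/z_\alpha$, and the concentric cubes of radius $z_\alpha/2$ have bounded overlap. Call $\alpha$ good if some $y\in\supp r\cap\supp\chi_\alpha$ has $\cN f(y)\le t\log(1+z_y)$. By \eqref{4E9} with $\tilde y=y$, the indices that are not good contribute at most the second term of the assertion.

If $\alpha$ is good, then \eqref{4E9} gives $\|\chi_\alpha A\|_\infty\le Ct\log(1+z_\alpha)$. For $z_\alpha$ larger than a constant it also gives $\|\nabla(\chi_\alpha A)\|_\infty\le Ctz_\alpha^{-1/2}\log(1+z_\alpha)$. We apply Proposition \ref{4P3} with $\rho=z_\alpha^{1/4}$ to each component $r_{ab}=(\curl j_r)_{ab}$, in each lattice plane parallel to $e_a$ and $e_b$. This yields
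$$
\Big|\sum_y\chi_\alpha(y)A(y)\cdot r(y)\Big|\le Ct\sum_x|j_r(x)|^2,
$$
where $x$ runs over the cube of radius z$_\alpha/2$. For the remaining bounded values of $z_\alpha$ the same inequality, with $x$ within distance $1$ of $\supp\chi_\alpha$, follows from $|r|\le|r|^2$. Summing over $\alpha$ completes the proof.
\end{proof}

\section{Clusters of vortices}\label{S5}
The last term in \eqref{4E8} may be negative, so we cannot simply remove a single cluster. We shall enlarge it until its interaction with the other vortices is small. The enlarged configuration will belong to the following deterministic class, in which $C_1\ge1$ is a constant fixed in the proof of Proposition \ref{5P5}.

\begin{definition}\label{5D3}
Let $y_0\in\bH$ have depth $z_0$, and let $n\ge16$. We denote by $\cR(y_0,n)$ the set of vortex configurations $r$ with $\|j_r\|^2\le n$ and the following properties.
\begin{itemize}
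\item[(a)] There are points $p_0=y_0',p_1,\ldots,p_m$ of $\bZ^s$ with $\sum_t|p_t-p_{t-1}|^{1/2}\le C_1n$, such that each $y\in\supp r$ satisfies $|y'-p_t|\le z_y$ for some $t$.
\item[(b)] Either $z_0^{1/2}\le C_1n$, or $z_y\ge z_0/2$ for all $y\in\supp r$.
\end{itemize}
\end{definition}

\begin{proposition}\label{5P5}
Let $y_0$ be a vortex site. There is a union of clusters $R\ni y_0$ such that $r=q\mathbf 1_R$ belongs to $\cR(y_0,n)$ for all $n\ge\max\{16,\|j_r\|^2\}$, and
\begin{equation}\label{5E1}
\Phi(\overline{w_r}\,h)-\Phi(h)\ge\frac14\|j_r\|^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\ell,\zeta\in\{1,2,4,\ldots\}$ and $b=\min\{\ell,\zeta\}$. A \emph{block} of width $\ell(B)=\ell$ and level $\zeta$ is a set $B=Q\times I$, where $Q\subset\bZ^s$ is a dyadic cube of side $\ell$ and $I\subset[\zeta,2\zeta)$ is a dyadic interval of length $b$. Any two blocks are nested or disjoint. Blocks with $\ell=\zeta$ will be called Whitney cubes. Put
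$$
\omega(B)=(\ell/b)^s\,b^{1/2}\ge\ell^{1/2},
$$
and call $B$ \emph{heavy} if it contains at least $\delta\omega(B)$ vortex sites, where $\delta\in(0,1)$.

Let $R$ be the smallest set containing $y_0$ with this property: if $y\in R$, $B$ is heavy and $\dist(y,B)\le\ell(B)$, then all vortex sites of $B$ belong to $R$. Such blocks $B$ will be called \emph{used}. A single vortex site is a heavy block. Hence $R$ is a union of clusters and is covered by the used blocks.

\emph{Step 1: the interaction.} Fix $y\in R$ and a dyadic $\ell$. A vortex site $x\notin R$ with $\ell/2<|x-y|\le\ell$ lies in a block of width $\ell$ which is not heavy. If $\ell\le z_y/2$, there are at most $C$ such blocks and they are cubes, so there are at most $C\delta\ell^{1/2}$ such sites. If $\ell>z_y/2$, there are at most $C$ such blocks of each level $\zeta\le2\ell$ and none of higher level. In this case the sum of $z_x$ over all such sites is at most
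$$
C\delta\sum_\zeta\zeta\,\ell^s\zeta^{1/2-s}\le C\delta\ell^s,
$$
since $s\ge2$. By \eqref{4E4} and \eqref{4E2},
$$
|(j_r,j_{q-r})|\le C\delta\sum_{y\in R}\Big(\sum_{\ell\le z_y/2}\ell^{5/2-d}+\sum_{\ell>z_y/2}\frac{z_y}{\ell}\Big)\le C\delta|R|\le C\delta\|j_r\|^2 .
$$
We fix $\delta$ so that the right hand side is at most $\frac14\|j_r\|^2$. Then \eqref{4E8} gives \eqref{5E1}.

\emph{Step 2: property} (b). If $R\subset U_{y_0}$, then (a) holds with $m=0$ and (b) is clear. Assume from now on that $R\not\subset U_{y_0}$. The maximal used blocks are disjoint and heavy, so the sum $\Omega$ of $\omega(B)$ over them satisfies $\Omega\le|R|/\delta\le Cn$.

Each $y\in R$ is the end of a chain $y_0,y_1,\ldots,y_k=y$ in $R$ such that $y_t$ lies in a maximal used block $B_t$ and $\dist(y_{t-1},B_t)\le\ell(B_t)$. Thus $|y_t-y_{t-1}|\le2\ell(B_t)$. We take a shortest chain, so that the blocks $B_t$ are distinct. Choosing $y\notin U_{y_0}$ we find $z_0^{1/2}\le2\sum_t\ell(B_t)^{1/2}\le2\Omega$. This proves (b).

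\emph{Step 3: the Whitney cubes.} Let $\gamma$ be the measure which spreads the mass $\omega(B)$ uniformly over each maximal used block, and has in addition an atom of mass $z_0^{1/2}$ at $y_0$. Its total mass is at most $3\Omega$. We claim that
\begin{equation}\label{5E2}
\gamma(U_y)\ge c\,z_y^{1/2},\qquad y\in R.
\end{equation}
Write $z=z_y$, take the chain leading to $y$, and let $t$ be the least index such that $y_t,\ldots,y_k$ are all within distance $z/4$ of $y$. If $t=0$, the atom gives \eqref{5E2}. Let $t>0$. If one of $B_t,\ldots,B_k$ has width greater than $z/4$, then its height $b$ is comparable with $z$, and it has at least $(z/4)^d$ points in $U_y$. Each of them has mass at least $b^{1/2-d}$, and \eqref{5E2} follows. Otherwise these blocks all lie in $U_y$, and the sum of their widths exceeds $z/8$ because $|y-y_{t-1}|>z/4$. Their total mass is then at least $(z/8)^{1/2}$. The claim is proved.

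Let $\mathcal W$ be the set of Whitney cubes which meet a used block. If $W\in\mathcal W$ is contained in a used block, then $\gamma(W)\ge\ell(W)^{1/2}$. If not, $W$ contains a point $y\in R$, and the sets $U_y$ chosen for different $W$ have bounded overlap. Therefore \eqref{5E2} yields
\begin{equation}\label{5E3}
\sum_{W\in\mathcal W}\ell(W)^{1/2}\le C\Omega .
\end{equation}

\emph{Step 4: property} (a). Mark one point in each $W\in\mathcal W$, taking $y_0$ in its own cube. We build a connected graph on $\mathcal W$, starting from that cube; the length of an edge is the distance between the marked points. Construct $R$ by adding one used block at a time. Suppose that a block is added on account of a point $y$, and let $B$ be the maximal used block containing it. If some Whitney cube meeting $B$ is not yet in the graph, we add all the cubes meeting $B$, join those which share a face, and join one of them to the cube of $y$.

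If $B$ has width $\ell$ and level $\zeta$, the last edge has length at most $C\max\{\ell,\zeta\}$. So the square roots of the lengths of the new edges add up to at most $C\sum_{W\cap B\neq\emptyset}\ell(W)^{1/2}$. Each $W$ is charged in this way at most once. By \eqref{5E3} the sum over all edges is at most $Cn$. We now walk around a spanning tree and project the marked points onto $\bZ^s$. Since $\ell(W)\le z_y$ for $y\in W$, this gives (a) with a constant $C_1$ depending only on $d$.
\end{proof}

\section{Vortices inside the domain}\label{S6}
We first estimate the two quantities which appear in Theorem \ref{2T1}. For a vortex configuration $r$ let $v_r=\big(\eps_x(w_r(x)-1)\big)_{x\in\bH}$.

\begin{proposition}\label{6P6}
For all $y_0\in\bH$ and $n\ge16$,
$$
\E\sup_{r\in\cR(y_0,n)}|(h,v_r)|\le C\eps n,\qquad\sup_{r\in\cR(y_0,n)}\|v_r\|\le\frac{C\eps n}{\log(n+z_0)} .
$$
\end{proposition}
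\begin{proof}
\emph{Step 1: extension of the noise.} Let $\xi$ be uniform in $[0,1]^s$. Consider the lattice path from the origin which, for $t=0,1,\ldots$, goes from $(\lfloor t\xi\rfloor,t)$ to $(\lfloor(t+1)\xi\rfloor,t)$ in at most $s$ steps and then takes the step $e_d$. Let $P_a(x)$ be the probability that it uses the edge from $x$ to $x+e_a$. The field $P$ is supported in the cone $z_x\ge0$, $|x'|\le z_x+1$, and $|P(x)|\le C(1+z_x)^{-s}$. Summing increments along the path, we get $w_r(y)-1=-\sum_{x,a}P_a(x-y)\partial_aw_r(x)$. Since $|\nabla w_r|\le|j_r|$, it follows that
\begin{equation}\label{6E1}
|(h,v_r)|\le\eps\sum_xf(x)|j_r(x)|,\qquad f=|F|,\qquad F_a(x)=\sum_y\frac{\eps_y}{\eps}\,h_y\,P_a(x-y).
\end{equation}
By \eqref{1E2},
\begin{equation}\label{6E2}
\E f(x)^2\le C\sum_{z=1}^{z_x}z^{-2}(1+z_x-z)^{-s}\le Cz_x^{-2}.
\end{equation}
This is a lattice form of the kernel estimate for the blow up of solutions with white noise boundary data, see \cite[Section 7]{BGPR}. The kernel $P$ is used instead of the Poisson kernel because it makes $F$ depend locally on $h$.

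For a dyadic cube $Q\subset\bZ^s$ of side $\ell=2^k$ let $T(Q)=3Q\times[1,2\ell]$, where $3Q$ is the concentric cube of side $3\ell$. Put
$$
X_Q=\ell^{-s}\sum_{x\in T(Q)}f(x)+\ell\max\{f(x)\colon x\in T(Q),\ z_x\ge\ell/4\}.
$$
This is a seminorm of the restriction $h_Q$ of $h$ to $9Q\times[1,2\ell]$. The $\ell^1$ norm of $P$ on each layer is at most $C$. By Young's inequality and \eqref{1E2}, the $\ell^2$ norm of $f$ on each layer of $T(Q)$ is thus at most $C\|h_Q\|$. Also $f(x)\le C\|h_Q\|/z_x$ on $T(Q)$, by the Cauchy--Schwarz inequality and the computation in \eqref{6E2}. As $s\ge2$, we obtain
\begin{equation}\label{6E3}
X_Q\le C\|h_Q\|,\qquad\E X_Q\le C_2(k+1).
\end{equation}
The second inequality follows from \eqref{6E2} and the usual bound on the maximum of $C\ell^d$ Gaussian variables. If $Q_k(y)$ is the dyadic cube of side $2^k$ containing $y'$, then
\begin{equation}\label{6E4}
\cN f(y)\le C\sum_{k\colon2^k\ge z_y}z_y2^{-k}X_{Q_k(y)} .
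\end{equation}

\emph{Step 2: the expected supremum.} Let $Y_Q=\big(X_Q-(C_2+1)(k+1)\big)_+$. By \eqref{6E3} and Gaussian concentration, $\P(Y_Q>u)\le\e^{-c(k+1+u)^2}$ for $u\ge0$. The cubes of side $2^k$ split into $9^s$ classes, in each of which the variables $Y_Q$ are independent. H\"older's inequality then shows that for any finite family $\mathcal Q$ of these cubes
\begin{equation}\label{6E5}
\log\E\exp\sum_{Q\in\mathcal Q}Y_Q\le C|\mathcal Q|\,\e^{-c(k+1)^2}.
\end{equation}
By \eqref{6E4}, $\cN f(y)\le t_0\log(1+z_y)+C\sum_{2^k\ge z_y}Y_{Q_k(y)}$ with a constant $t_0$. We apply Proposition \ref{4P4} with $t=2t_0$. A cube of side $2^k$ corresponds to $2^{kd}$ points $y$ with $z_y\le2^k$, and hence
\begin{equation}\label{6E6}
\sum_xf(x)|j_r(x)|\le Cn+C\sum_{k\ge0}2^{kd}\sum_{Q\in\mathcal Q_k(r)}Y_Q,
\end{equation}
where $\mathcal Q_k(r)=\{Q_k(y)\colon y\in\supp r,\ z_y\le2^k\}$.

Fix $k$, and put $L=2^{(2d+2)k}$ and $M=C_1nL^{-1/2}$. From the sequence in Definition \ref{5D3}(a) select $p_0$, and then successively the first later point at distance greater than $L$ from the last selected one. Divide the selected points by $L$ and take integer parts. This gives points $\pi_0,\pi_1,\ldots$ of $\bZ^s$, where $\pi_0$ does not depend on $r$. By subadditivity of the square root,
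$$
\sum_{i\ge1}\big(1+|\pi_i-\pi_{i-1}|^{1/2}\big)\le3M .
$$
There are at most $\e^{CM}$ such sequences. Indeed, there is only one if $3M<1$. In general their number is at most $2\e^{3aM}$, where $a$ is chosen so that $\sum_{p\in\bZ^s}\e^{-a(1+|p|^{1/2})}\le1/2$.

All cubes of $\mathcal Q_k(r)$ lie within distance $4L$ of the points $L\pi_i$. Thus $\mathcal Q_k(r)$ is contained in one of at most $\e^{CM}$ deterministic families, each with at most $C(1+M)L^s$ elements. Jensen's inequality and \eqref{6E5} give
$$
\E\sup_r\sum_{Q\in\mathcal Q_k(r)}Y_Q\le CM+C(1+M)L^s\e^{-c(k+1)^2}\le Cn\,2^{-(d+1)k}.
$$
Together with \eqref{6E1} and \eqref{6E6} this proves the first assertion.

\emph{Step 3: the diameter.} We now use \eqref{6E1} with a deterministic $h$ of norm one. By \eqref{6E3}, the sum of $X_Q^2$ over the cubes of a given side is at most $C$. In particular $\cN f\le C_3$, by \eqref{6E4}. For $Z\ge1$, Proposition \ref{4P4} with $t=C_3/\log(1+Z)$ gives
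\begin{equation}\label{6E7}
\eps^{-1}|(h,v_r)|\le\frac{Cn}{\log(1+Z)}+C\sum_{y\in\supp r,\ z_y<Z}\cN f(y).
\end{equation}
Insert \eqref{6E4} in the last sum and recall that $|\supp r|\le Cn$. The terms with $2^k\ge Z^2$ contribute at most $Cn/Z$. By the Cauchy--Schwarz inequality each smaller $k$ contributes at most $Cn^{1/2}2^{kd/2}$, and these add up to at most $Cn^{1/2}Z^d$. Taking $Z=n^{1/(4d)}$ we get $\|v_r\|\le C\eps n/\log n$. This suffices if $z_0^{1/2}\le C_1n$. In the opposite case $z_0\ge n$, and we take $Z=z_0/2$. By Definition \ref{5D3}(b) the sum in \eqref{6E7} is then empty.
\end{proof}

We are ready to prove that the ground state has topological order.

\begin{theorem}\label{6T2}
Let $d\ge3$. There is $\eps_0>0$, depending only on $d$, such that if \eqref{1E2} holds with $0<\eps\le\eps_0$, then for all $y\in\bH$ and $m\ge1$,
$$
\P\left(y\text{ belongs to a cluster of at least }m\text{ vortex sites}\right)\le C\exp\left(-c\,\eps^{-2}\log^2(m+z_y)\right).
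$$
\end{theorem}
\begin{proof}
Put $Y_r=\Phi(\overline{w_r}\,h)-\Phi(h)$, which depends on $r$ only through $v_r$. Given $r$ and $\rho$, write $\overline{w_r}=\e^{\ii g}\,\overline{w_\rho}$ with $|g|\le\frac\pi2|w_r-w_\rho|$. Since $\overline{w_\rho}\,h$ has the law of $h$, Corollary \ref{3C1} shows that Theorem \ref{2T1} applies to the process $Y_r$, indexed by the points $\frac\pi2v_r$ with $r\in\cR(y,n)\cup\{0\}$. Take $u=c\,\eps^{-1}\log(n+z_y)$. If $c$ and $\eps_0$ are small, Proposition \ref{6P6} yields
\begin{equation}\label{6E8}
\P\Big(\sup_{r\in\cR(y,n)}Y_r\ge\frac n8\Big)\le2\exp\left(-c^2\eps^{-2}\log^2(n+z_y)\right).
\end{equation}
Suppose that $y$ belongs to a cluster of at least $m$ sites. Let $r$ be given by Proposition \ref{5P5}, and let $n$ be the power of $2$ with $n/2<\|j_r\|^2\le n$. By \eqref{4E2}, $n\ge\max\{16,cm\}$. By \eqref{5E1}, the event in \eqref{6E8} occurs for this $n$. It remains to sum \eqref{6E8} over all such powers of $2$.
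\end{proof}

\section{Phase and magnetisation}\label{S7}
In this section $Q$ is a horizontal cube, that is an $s$-dimensional cube of side $\ell\ge2$ in some layer of $\bH$, and $M_Q=|Q|^{-1}\sum_{x\in Q}\sigma_x$.

\subsection{Fluctuations of the phase}
We define the real-valued phase of the ground state by
$$
\theta(x)=-\sum_{t\ge0}\eta_d(x+te_d).
$$
The series converges because $\sigma\to1$ at infinity, and $\sigma=\e^{\ii\theta}$. Moreover $\partial_d\theta=\eta_d$ and $\partial_\mu\theta(x)-\eta_\mu(x)=-\sum_{t\ge0}q_{\mu d}(x+te_d)$. By Theorem \ref{6T2}, for small $\eps$ we therefore have $\nabla\theta(x)=\eta(x)$ except with probability at most $C\exp(-c\,\eps^{-2}\log^2(1+z_x))$.

\begin{theorem}\label{7T3}
Under the assumptions of Theorem \ref{6T2},
$$
\frac1{|Q|^2}\sum_{x,y\in Q}\E\big(\theta(x)-\theta(y)\big)^2\le C\eps^2\times
\begin{cases}
\log\ell&\text{if }d=3,\\
1&\text{if }d\ge4.
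\end{cases}
$$
In particular, if $d\ge4$ then $\E|M_Q|^2\ge1-C\eps^2$ for every $Q$.
\end{theorem}
\begin{proof}
By Corollary \ref{4C2}, $\theta=\varphi+\psi$, where $\psi(x)=-\sum_{t\ge0}(j_q)_d(x+te_d)$. Corollary \ref{3C1} and \eqref{1E2} give
$$
\E\big(\varphi(x)-\varphi(y)\big)^2\le\eps^2\sum_{p\in\bH}z_p^{-2}\big(\cG(x,p)-\cG(y,p)\big)^2 .
$$
By \eqref{4E1}, for $x,y\in Q$ the sum of $(\cG(x,p)-\cG(y,p))^2$ over any one layer is at most $C\log\ell$ if $d=3$, and at most $C$ if $d\ge4$. So $\varphi$ obeys the required bound.

Let $z$ be the depth of $Q$. By \eqref{4E5}, $\psi(\cdot,z)=\sum_{\zeta\ge1}\sum_\mu J_{\zeta,\mu}*q_{\mu d}(\cdot,\zeta)$, with convolution on $\bZ^s$ and
$$
J_{\zeta,\mu}(x')=-\sum_{t\ge z}\partial_\mu^*\big[G(x',t-\zeta)-G(x',t+\zeta)\big].
$$
The bracket is a sum of $2\zeta$ vertical differences of $G$. Hence \eqref{4E1} gives
\begin{equation}\label{7E1}
|\nabla J_{\zeta,\mu}(x')|\le C\zeta\br{x'}^{-s-1}.
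\end{equation}
Next, let $a^2=\sum_\mu|\e^{\ii k_\mu}-1|^2=2\cosh\kappa-2$, where $0\le\kappa\le a$. The horizontal Fourier transform of the bracket is $(\e^{-\kappa|t-\zeta|}-\e^{-\kappa(t+\zeta)})/(2\sinh\kappa)$. It is non-negative, and its sum over $t\ge1$ is $(1-\e^{-\kappa\zeta})/a^2\le\zeta/a$. Therefore convolution with $J_{\zeta,\mu}$ has norm at most $\zeta$ on $\ell^2(\bZ^s)$.

Let $p(\zeta)$ be the supremum, over sites of depth $\zeta$, of the probability of being a vortex site. Split $q_{\mu d}(\cdot,\zeta)$ into its parts inside and outside the projection of $3Q$. For the first part we use the operator norm, and for the second we use \eqref{7E1} and Minkowski's inequality. By Theorem \ref{6T2} we obtain
$$
\Big(\frac1{|Q|^2}\sum_{x,y\in Q}\E\big(\psi(x)-\psi(y)\big)^2\Big)^{1/2}\le C\sum_{\zeta\ge1}\zeta\,p(\zeta)^{1/2}\le C\e^{-c/\eps^2}\le C\eps .
$$
The last assertion follows because $|M_Q|^2$ is the average of $\cos(\theta(x)-\theta(y))$ over $Q\times Q$.
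\end{proof}

\subsection{The case of $d=3$}\label{S72}
The loss of magnetisation holds in greater generality. Let the spins be unit vectors of $\bR^N$, $N\ge2$, and let $h_x$ be standard Gaussian in $\bR^N$. Replace the first term of \eqref{1E1} by the sum of $U(\sigma_x,\sigma_y)$ over the edges of $\bH$. We allow $U=1-\sigma_x\cdot\sigma_y$. For $N=2$ we also allow $U=V(\eta)$, where $V$ is even and $2\pi$-periodic and $V(t)-t^2/2$ is concave; this includes \eqref{1E1}.

Let $B=\{x\in\bH\colon\dist(x,Q)\le\ell\}$. We write $\mathsf E$ for the Gibbs expectation at inverse temperature $\beta\in(0,\infty]$ in a finite set $\Lambda\supset B$, with any deterministic boundary spins. For $\beta=\infty$ this means evaluation at a minimiser, and the ground state of Definition \ref{3D1} is admitted too.

The proof below combines the Bogoliubov inequality, in the classical form of Mermin \cite{M}, with the Gaussian integration by parts of Schwartz and Soffer \cite{SS}. Averaging over local rotations of the field is also the key step in \cite{AW,DHP}.

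\begin{theorem}\label{7T4}
Let $d=3$ and assume \eqref{1E2} with any $\eps>0$. If $\eps_x\ge\eps_*>0$ on $Q$, then
$$
\E\,\mathsf E|M_Q|\le C\eps_*^{-1/2}(\log\ell)^{-1/4}+C\big(1+\eps+\beta^{-1}\big)\ell^{-1/2}.
$$
\end{theorem}
\begin{proof}
We may assume that $\ell$ is large. We freeze the fields outside $B$, so that $\E$ now refers to the fields in $B$. Fix a unit vector $\mathbf e\in\bR^N$ and put $\lambda=\ell^{-1/2}$. Let $\Psi_{\mathbf e}$ be the increase of $\beta^{-1}\log Z$, where $Z$ is the partition function, when $-\lambda|Q|M_Q\cdot\mathbf e$ is added to the energy. For $\beta=\infty$ it is the decrease of the minimal energy. We shall show that
\begin{equation}\label{7E2}
\E\Psi_{\mathbf e}\le C\lambda|Q|\,\eps_*^{-1/2}(\log\ell)^{-1/4}.
\end{equation}
The constant will not depend on $U$, $\beta$ or $\Lambda$. It is therefore enough to treat smooth $U$ and finite $\beta$ and $\Lambda$. The other cases follow by mollifying $V$ and letting $\beta\to\infty$ and $\Lambda\uparrow\bH$.

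Let $\sigma^\parallel$ and $\sigma^\perp$ be the components of a spin along $\mathbf e$ and along a fixed unit vector $\mathbf e^\perp$ orthogonal to it. Denote by $\mathsf E_\lambda$ the Gibbs expectation with the added term. For $x,y\in Q$ put
$$
m_x=\E\,\mathsf E_\lambda\sigma_x^\parallel,\qquad\chi_{xy}=\beta\,\E\,\mathsf{Cov}_\lambda(\sigma_x^\perp,\sigma_y^\perp).
$$
Gaussian integration by parts gives $\E\big[h_y^\perp\,\mathsf E_\lambda\sigma_x^\perp\big]=\eps_y\chi_{xy}$. By Bessel's inequality $\sum_y\eps_y^2\chi_{xy}^2\le1$, and so
\begin{equation}\label{7E3}
\Tr\chi^2\le\eps_*^{-2}|Q| .
\end{equation}

Let $u$ and $v$ be deterministic functions supported in $Q$ and $B$, respectively. Add $-t\sum_xu_x\sigma_x^\perp$ to the energy. Then, in all terms except the random field term, rotate each $\sigma_x$ by the angle $\alpha v_x$ from $\mathbf e$ towards $\mathbf e^\perp$. Call the result $H_{\alpha,t}$. By a change of variables and the rotation invariance of the law of each $h_x$, the corresponding $\E\log Z$ does not depend on $\alpha$. Its derivatives $\partial_\alpha^2$ and $\partial_\alpha\partial_t$ at the origin therefore vanish. With $A=\partial_\alpha H_{0,0}$ this reads
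\begin{gather*}
\beta\,\E\,\mathsf{Var}_\lambda A=\E\,\mathsf E_\lambda\partial_\alpha^2H_{0,0}\le\|\nabla v\|^2+\lambda\sum_{x\in Q}v_x^2,\\
\beta\,\E\,\mathsf{Cov}_\lambda\Big(A,\sum_xu_x\sigma_x^\perp\Big)=\sum_xu_xv_xm_x .
\end{gather*}
Let $\Gamma$ be the Green kernel of $-\Delta+\lambda\mathbf 1_Q$ on the graph $\bH$, with zero values outside $B$. Take $v=\Gamma(mu)$. The Cauchy--Schwarz inequality gives $(mu,\Gamma(mu))\le(u,\chi u)$. Thus the non-negative definite matrix $(m_x\Gamma(x,y)m_y)_{x,y\in Q}$ is dominated by $\chi$, and
\begin{equation}\label{7E4}
\sum_{x,y\in Q}m_x^2\,\Gamma(x,y)^2\,m_y^2\le\Tr\chi^2 .
\end{equation}

By the maximum principle, the resolvent identity and \eqref{4E1}, for $x,y\in Q$,
$$
\Gamma(x,y)\ge\cG(x,y)-\frac C\ell-\lambda\sum_{p\in Q}\cG(x,p)\cG(p,y)\ge\frac{c}{\br{x-y}}-C\ell^{-1/2}\log\ell .
$$
Hence $\Gamma(x,y)\ge c\br{x-y}^{-1}$ when $|x-y|\le\ell^{1/4}$. It follows that
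$$
\Gamma(x,y)^2\ge c\sum_{k\colon2^k\le\ell^{1/4}}4^{-k}\,\mathbf 1\{Q_k(x)=Q_k(y)\}.
$$
At most $C4^{-k}|Q|$ dyadic squares of side $2^k$ meet the projection of $Q$. By the Cauchy--Schwarz inequality, each $k$ thus contributes at least $c|Q|^{-1}(\sum_xm_x^2)^2$ to the left hand side of \eqref{7E4}. Comparing with \eqref{7E3} we find
$$
\frac1{|Q|}\sum_{x\in Q}m_x^2\le C\eps_*^{-1}(\log\ell)^{-1/2}.
$$
Convexity of $\log Z$ in the added field gives $\E\Psi_{\mathbf e}\le\lambda\sum_xm_x$, and \eqref{7E2} follows.

Finally, let $\mathbf e$ run over the $2N$ coordinate directions. Since $\Psi_{\mathbf e}=\beta^{-1}\log\mathsf E\,\e^{\beta\lambda|Q|M_Q\cdot\mathbf e}$, Jensen's inequality gives
$$
\lambda|Q|\,\mathsf E\max_{\mathbf e}M_Q\cdot\mathbf e\le\max_{\mathbf e}\Psi_{\mathbf e}+\beta^{-1}\log(2N).
$$
For $\beta=\infty$ the same follows by using the minimiser as a competitor. By the Gaussian Poincar\'e inequality, the variance of $\Psi_{\mathbf e}$ is at most $4\sum_{x\in B}\eps_x^2\le C\eps^2\ell^2$. We take expectations, use \eqref{7E2}, and divide by $\lambda|Q|=\ell^{3/2}$.
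\end{proof}

Combining Theorems \ref{6T2}, \ref{7T3} and \ref{7T4} we arrive at the following description of the ground state.

\begin{corollary}
Consider Example \ref{3Ex2} with $\eps>0$ sufficiently small. The following statements hold uniformly in the box carrying the field, for horizontal cubes $Q$ of side $\ell$ in this box.

$(i)$ If $d=3$, then in every fixed layer $\E|M_Q|\to0$ as $\ell\to\infty$. At the same time the vortices satisfy \eqref{1E3}, and the mean square oscillation of the phase on $Q$ is at most $C\eps^2\log\ell$.

$(ii)$ If $d\ge4$, then the vortices satisfy \eqref{1E3} and $\E|M_Q|^2\ge1/2$ for every $Q$.

The same is true for Example \ref{3Ex1}, with $Q$ in the part of the boundary layer that carries the field.
\end{corollary}

\end{document}
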